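\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\IR}{\mathbb R}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}

\title{The lifting problem for universal quadratic forms; \\ fields of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that only finitely many totally real number fields admit a universal positive definite quadratic form with rational integer coefficients. Neither the degree of the field nor the number of variables is restricted. This settles the question of finiteness in the lifting problem of V. Kala and P. Yatsyna.
\end{abstract}

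\section{Introduction}

Every totally real number field $K$ carries a {\em universal} quadratic form, that is, a totally positive definite integral form which represents all the totally positive integers of $K$. This follows from \cite{HKK}. Occasionally the coefficients can be taken to be rational. By a {\em $\IZ$-form} we mean a positive definite form $\sum_{i\le j}q_{ij}X_iX_j$ with all $q_{ij}\in\IZ$, the cross coefficients being allowed to be odd. Three fields over which a $\IZ$-form is universal are shown in Table 1. Siegel \cite{Si} proved that, for sums of squares, the first two are the only examples. The {\em lifting problem} of Kala and Yatsyna \cite{KY1} asks which fields occur when all $\IZ$-forms are allowed.

\begin{table}[h]
\centering
\caption{Fields with a universal $\IZ$-form}
\begin{tabular}{|c|c|c|}\hline
field & form & source\\ \hline
$\IQ$ & $x^2+y^2+z^2+w^2$ & Lagrange\\ \hline
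$\IQ(\sqrt5)$ & $x^2+y^2+z^2$ & \cite{Ma}\\ \hline
$\IQ(\cos 2\pi/7)$ & $x^2+y^2+z^2+w^2+xy+xz+xw$ & \cite{KY1}\\ \hline
\end{tabular}
\end{table}

In \cite{KY1} it is shown that there is no further quadratic example, and none of degree $3,4,5$ or $7$ with principal codifferent. Kim and Lee \cite{KL} dealt with all cubic and biquadratic fields. In \cite{KY2} the number of fields is shown to be finite once both the degree and the number of variables are fixed, and Kala, Kim and Lee \cite{KKL} removed the restriction on the number of variables. Each of these results bounds the degree in advance.

In this paper we show that the number of fields is finite over all degrees taken together.

\medskip

The survey \cite{Ka} gives a general account of universal forms. Much of the subject concerns the least number of variables needed, which is unbounded already for quadratic fields \cite{BK}. Kitaoka's conjecture, that only finitely many fields have a universal classical form in three variables, has recently been proved by Kala, Kominers, Oller and Yatsyna \cite{KKOY}. Lower bounds for the number of variables do not decide the lifting problem, since a universal $\IZ$-form may have as many variables as we please.

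\medskip

We first describe how the degree is bounded. The plan is taken from the work of Maclachlan and Martin \cite{MM} on two-generator arithmetic Kleinian groups. There, definiteness at the real places confines the conjugates of an integral parameter to short intervals, and geometry bounds it at the remaining place. Estimates for its norm and, through an inequality of Schur \cite{S}, for its discriminant then restrict the degree.

Here the parameters are the variables in a representation $\alpha=Q(x_1,\ldots,x_n)$, and the definiteness of $Q$ confines their conjugates. The regions which arise are too large to exclude any one parameter. We therefore apply the discriminant and norm estimates to many parameters at once. This bounds the number of elements of a given norm in terms of the number of elements of smaller norm. It follows that a field of degree $d$ with a universal $\IZ$-form has at most $\exp((\log d)^{O(1)})$ integers of bounded height (\S 3).

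A geometric argument gives the opposite conclusion. The integers of such a field must avoid a very large box (\S 4), and this forces at least $2^d$ of them to have bounded height (\S 5). Here we rely on theorems on lattices due to Shapira and Weiss \cite{SW} and to Regev and Stephens-Davidowitz \cite{RS1,RS2}, together with the solution of the slicing problem by Klartag and Lehec \cite{KLe}.

\medskip

The argument does not need the same form to serve for every $\alpha$, nor the ring to be maximal. We say that an order $\cO$ in a totally real number field has the {\em lifting property} if each totally positive $\alpha\in\cO$ is represented over $\cO$ by some $\IZ$-form, which may depend on $\alpha$. Our main result is the following.

\begin{theorem}\label{main}
Up to isomorphism, only finitely many orders in totally real number fields have the lifting property.
\end{theorem}

Taking maximal orders we obtain the two statements below.

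\begin{corollary}
Only finitely many totally real number fields admit a universal $\IZ$-form.
\end{corollary}

\begin{corollary}\label{degree}
There is an absolute constant $d_0$ such that every totally real field of degree greater than $d_0$ contains a totally positive integer which is represented by no $\IZ$-form, in any number of variables, over the integers of that field.
\end{corollary}

\noindent{\bf Notes:} We do not prove that Table 1 is complete. The value of $d_0$ which the proof would give is far beyond the reach of any enumeration. Throughout, $c_1,c_2,\ldots$ are absolute constants.

\section{$\IZ$-forms over Totally Real Orders}

\subsection{Parameters}

Let $\cO$ be an order in a totally real field $K$ of degree $d$. We use the embeddings $\sigma_1,\ldots,\sigma_d$ to regard $K$ as a subring of $\IR^d$. Products, quotients, absolute values and other functions of vectors are taken coordinate by coordinate, and $v\prec w$ means that $v_i<w_i$ for every $i$. Put
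\[ \av(v)=\frac1d\sum_i v_i,\qquad \nu(v)=\prod_i|v_i|^{1/d},\qquad H(v)=\nu(1+v^2). \]
We use $H$ as a height. The function $\nu$ is multiplicative, and for vectors with non-negative coordinates the AM/GM inequality gives
\begin{equation}\label{amgm}
\nu(v)\le \av(v),\qquad \nu(v)+\nu(w)\le\nu(v+w).
\end{equation}
For non-zero $x\in\cO$ we have $\nu(x)=|N(x)|^{1/d}\ge1$, with equality just for units. Let $P(t)$ be the number of non-zero $x\in\cO$ with $\nu(x)\le t$, counted up to multiplication by units of $\cO$. It is finite, since $x\cO$ has index $\nu(x)^d$ in $\cO$.

Finally $D$ denotes the $d$-th root of the discriminant of $\cO$, so that $\cO$ is a lattice of co-volume $D^{d/2}$ in $\IR^d$.

\subsection{Reduced representations}

Suppose that $\alpha=Q(x_1,\ldots,x_n)\succ0$, where $Q$ is a $\IZ$-form and $x_i\in\cO$. Let $M$ be the $\IZ$-span of the $x_i$. Expressing the $x_i$ in a basis of $M$ composes $Q$ with an injective integral linear map, and so gives another $\IZ$-form. We may thus take $x_1,\ldots,x_n$ to be any basis of $M$. Then $n\le d$ and
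\begin{equation}\label{rep}
\alpha=\frac12\sum_{i,j}a_{ij}x_ix_j ,
\end{equation}
where $A=(a_{ij})$ is a positive definite symmetric integer matrix with even diagonal.

Give $\IR^d$ the Euclidean norm $\|v\|^2=\av(v^2/\alpha)$, and let $G$ be the Gram matrix of the basis. Dividing (\ref{rep}) by $\alpha$ and averaging, and using (\ref{amgm}), we find
\begin{equation}\label{trace}
\tr(AG)=2,\qquad \nu(v)^2\le\nu(\alpha)\|v\|^2\quad (v\in\IR^d).
\end{equation}

The next estimate comes from Kitaoka's treatment of tensor products of lattices \cite[Chap. 7]{Ki}, which was brought to the lifting problem in \cite{KY1}; see also \cite{KL}. Fix $0\le j<n$, put $k=n-j$, and project $M$ orthogonally to $x_1,\ldots,x_j$. Let $G'$ be the Gram matrix of the images of $x_{j+1},\ldots,x_n$, and $A'$ the corresponding $k\times k$ block of $A$. If $G'$ is bordered with zeros, then $G-G'$ is positive semi-definite. Hence
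\begin{equation}\label{det}
2\ge\tr(A'G')\ge k\,(\det A'\,\det G')^{1/k}.
\end{equation}
So the projected lattice has a non-zero vector of squared length at most
\[ \frac{2\gamma_k}{k\,(\det A')^{1/k}}, \]
where $\gamma_k$ is Hermite's constant. The positive integer $\det A'$ is at least $2$ when $k=1$ and at least $3$ when $k=2$. We use the classical bounds $\gamma_k\le(4/3)^{(k-1)/2}$ for $k\le4$ and $\gamma_k\le1+k/4$ for $k\ge5$. The displayed quantity is then at most $1$ for $k=1$, and at most $9/10$ for all $k\ge2$.

Now choose the basis in the manner of Korkine and Zolotarev, so that each $x_{j+1}$ projects to a shortest non-zero vector of the projected lattice. We remain free to subtract from $x_{j+1}$ an integral combination of its predecessors. This leads to the following.

\begin{lemma}\label{reduced}
If $\alpha\succ0$ is represented over $\cO$ by a $\IZ$-form, then it has a representation (\ref{rep}), with $x_1,\ldots,x_n$ linearly independent over $\IZ$, such that
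\begin{enumerate}
\item $x_j=x_j^*+\sum_{k<j}\mu_{jk}x_k$, where $0\le\mu_{jk}<1$, $\|x_j^*\|\le1$ and $x_j^*$ is orthogonal to $x_1,\ldots,x_{j-1}$,
\item $\|x_j\|\le2^{j-1}$ for all $j$, and $\|x_1\|^2\le9/10$ if $n\ge2$,
\item $(n\,\nu(\alpha))^{-n}\le\det G\le(2/n)^n$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} Part 1 and the bound on $\|x_1\|$ have just been shown, and $\|x_j\|\le2^{j-1}$ follows from part 1 by induction. The upper bound in part 3 is (\ref{det}) with $k=n$. For the lower bound, (\ref{trace}) gives $1/\nu(\alpha)\le\|x_1\|^2\le\gamma_n(\det G)^{1/n}$, and $\gamma_n\le n$. \hfill$\Box$

\subsection{Units}

\begin{lemma}\label{units}
If $\cO$ has the lifting property, then it has units of every signature, and $P(t)=1$ for $1\le t<10/9$.
\end{lemma}
\noindent{\bf Proof.} Let $\alpha\in\cO$ be totally positive with $\nu(\alpha)<10/9$. By (\ref{trace}) we have $\|x_1\|^2>9/10$ in Lemma \ref{reduced}, so that $n=1$. Thus $\alpha=qx_1^2$ for a positive integer $q\le\nu(\alpha)$, and so $\alpha=x_1^2$.

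In particular, totally positive units are squares of units. By Dirichlet's theorem the squares have index $2^d$ in the unit group, so all $2^d$ signatures occur. Now take a non-zero non-unit $\alpha$ with $\nu(\alpha)$ least. We may assume that $\alpha\succ0$. It cannot be a square, by minimality, and hence $\nu(\alpha)\ge10/9$. \hfill$\Box$

\section{The possible elements of small norm}

For $w,c\in\IR^d$ with $w\succ0$, and $\tau\ge1$, define
\[ T(w,c,\tau)=\{y\in\cO:\ \nu(w^2+(y-c)^2)\le2\tau\,\nu(w)\}. \]
We bound the size of this set in two stages, for an arbitrary order $\cO$. The lifting property enters in \S 3.3. Call two distinct elements $y,y'$ of $T=T(w,c,\tau)$ {\em close} if $\nu(y-y')\le1.01\tau$.

\subsection{Discriminant Method}

For $y\in T$ introduce polar coordinates at each place, so that $w=r\cos\phi$ and $y-c=r\sin\phi$ with $r,\phi\in\IR^d$ and $r\succ0$. For two elements of $T$ we have
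\begin{equation}\label{polar}
w\,(y-y')=rr'\sin(\phi-\phi'),\qquad \nu(y-y')\le2\tau\,\nu(\sin(\phi-\phi')).
\end{equation}
Schur's bound \cite{S} for $m$ points $\zeta_j$ on the unit circle is $\prod_{j<k}|\zeta_j-\zeta_k|^2\le m^m$. (It is Hadamard's inequality for the Vandermonde determinant.) Given $y_1,\ldots,y_m\in T$, we apply it at each place to the points $e^{2i\phi}$, whose mutual distances are the numbers $2|\sin(\phi-\phi')|$. With (\ref{polar}) this gives
\[ \prod_{j<k}\nu(y_j-y_k)\le\left(\tau\,m^{1/(m-1)}\right)^{m(m-1)/2}. \]
Since $1000^{1/999}<1.01$, any $1000$ elements of $T$ include a close pair. Suppose that every pairwise close subset of $T$ has at most $N_0$ elements. The Erd\H{o}s--Szekeres bound for Ramsey numbers \cite{ES} then yields
\begin{equation}\label{ramsey}
|T|<\binom{N_0+999}{999}\le(N_0+1)^{999}.
\end{equation}

\subsection{Norm Method}

It remains to find $N_0$. Let $S$ be the set of prime ideals of the maximal order of $K$ which divide some non-zero $x\in\cO$ with $\nu(x)\le1.01\tau$. Each such $x$ has norm at most $(2\tau)^d$ in absolute value, so
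\begin{equation}\label{S}
|S|\le P(1.01\tau)\,d\log_2(2\tau).
\end{equation}

Take $7m$ pairwise close elements of $T$, where $m\ge2$. Order them by their images under $\sigma_1$ and cut them into seven consecutive blocks of $m$. Let $y_1,\ldots,y_m$ be a block whose image has least diameter, say $\ell$. On one side of it lie at least three other blocks. Let $z_1,\ldots,z_m$ be the third of these, so that the images of our two blocks are at least $2\ell$ apart. By Cauchy's determinant formula,
\begin{equation}\label{cauchy}
R=\det\left(\frac{y_i-z_i}{y_i-z_j}\right)_{i,j}
=\pm\prod_{i<j}\frac{(y_i-y_j)(z_i-z_j)}{(y_i-z_j)(y_j-z_i)} .
\end{equation}
The product shows that $R$ is non-zero, and is a unit at every prime outside $S$. We estimate it at the other places.

At $\sigma_1$, each factor of the product has absolute value at most $1/2$. Indeed, if $z_j$ is the further of $z_i,z_j$ from the first block, then $|z_i-z_j|\le|y_i-z_j|$ and $|y_i-y_j|\le\ell\le|y_j-z_i|/2$ at this place. The other case is symmetric. So $|\sigma_1(R)|\le2^{-m(m-1)/2}$.

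At any other real place we expand the determinant and substitute (\ref{polar}). In each of the $m!$ terms the factors $w$ and $r$ cancel, leaving a product of $m$ quotients of sines. As $\nu(y_i-z_j)\ge1$, (\ref{polar}) shows that the product of the $d$ sines belonging to a given pair is at least $(2\tau)^{-d}$ in absolute value. The same is then true of each one of them. So $R$ has absolute value at most $m!\,(2\tau)^{dm}$ there.

At a prime ${\cal P}\in S$, with the normalisation used in the product formula, we have $(2\tau)^{-d}\le|N(y_i-z_j)|^{-1}\le|y_i-z_j|_{\cal P}\le1$. Expanding the determinant gives $|R|_{\cal P}\le(2\tau)^{dm}$.

The product formula now yields
\[ 1\le2^{-m(m-1)/2}\,m^{dm}\,(2\tau)^{dm(d+|S|)}, \]
that is, $m-1\le2d\log_2m+2d(d+|S|)\log_2(2\tau)$. Since $\log_2m\le2\sqrt m$, we may take $N_0$ to be bounded by a fixed polynomial in $d$, $|S|$ and $\tau$. Combining this with (\ref{ramsey}) and (\ref{S}), we have proved:

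\begin{lemma}\label{count}
There is an absolute constant $c_1\ge1$ such that, for every order $\cO$ and all $w\succ0$, $c$ and $\tau\ge1$,
\[ |T(w,c,\tau)|\le\big(2d\tau\,P(1.01\tau)\big)^{c_1}. \]
\end{lemma}

\subsection{Descent Method}

Now let $\cO$ have the lifting property, and fix $t\ge10/9$. We shall bound $P(t)$ in terms of $P(0.97t)$. Put
\[ \tau=t/1.05,\qquad Z=\big(2dt\,P(0.97t)\big)^{c_1}. \]
Then $\tau\ge1$ and $1.01\tau<0.97t$, so every set $T(w,c,\tau)$ has at most $Z$ elements.

By Lemma \ref{units}, each class counted by $P(t)$ contains a totally positive $\alpha$. Represent it as in Lemma \ref{reduced}. By (\ref{trace}), $\nu(x_1)\le\sqrt t<0.97t$. We may multiply all the $x_j$ by a unit, and $\alpha$ by its square, without changing $A$ or $G$. So we can arrange that $x_1$ lies in a fixed set of $P(0.97t)$ elements. If $n=1$, then $\alpha=qx_1^2$ with $q\le t$, and there are at most $t$ possibilities for each $x_1$.

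Suppose then that $n\ge2$, and put $w=1.05\,|x_1|$. Thus $\nu(w)\ge1.05$ and $\|w\|^2<0.993$. If $y\in\cO$ and $c\in\IR^d$ satisfy $\|y-c\|^2\le1.005$, then (\ref{amgm}) gives
\[ \nu(w^2+(y-c)^2)\le\nu(\alpha)\left(\|w\|^2+\|y-c\|^2\right)\le2t\le2\tau\,\nu(w). \]
In other words,
\begin{equation}\label{key}
\|y-c\|^2\le1.005\quad\Longrightarrow\quad y\in T(w,c,\tau).
\end{equation}
Although the norm on the left depends on $\alpha$, the set on the right depends only on $x_1$, $c$ and $t$. We use this to bound $n$ and the number of choices of $x_2,\ldots,x_n$, and then count the matrices $A$.

\medskip

\noindent{\em The number of variables.} Let $V_n$ be the volume of the unit ball of $\IR^n$. By Blichfeldt's principle and part 3 of Lemma \ref{reduced}, the number of $y\in M$ with $\|y\|\le1$ is at least
\[ 2^{-n}V_n(\det G)^{-1/2}\ge2^{-n}V_n(n/2)^{n/2}. \]
By Stirling's formula the right side is asymptotic to $(\pi e/4)^{n/2}/\sqrt{\pi n}$, and $\pi e/4>2$. By (\ref{key}) with $c=0$, the number of such $y$ is at most $Z$. Hence $n\le c_2\log Z$.

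\medskip

\noindent{\em The variables.} Suppose that $n$ and $x_1,\ldots,x_{j-1}$ are known. Round each $\mu_{jk}$ down to a multiple $\mu'_{jk}$ of $2^{-n-5}$, and put $c=\sum_{k<j}\mu'_{jk}x_k$. There are at most $2^{n(n+5)}$ possibilities for $c$. The vector $x_j-c$ is the sum of $x_j^*$ and a vector orthogonal to it of length at most $2^{-5}$. So (\ref{key}) applies, and there are at most $2^{n(n+5)}Z$ possibilities for $x_j$.

\medskip

\noindent{\em The form.} By Lemma \ref{reduced}, $\tr G\le4^n$ and $\det G\ge(nt)^{-n}$. So the least eigenvalue of $G$ is at least $(nt)^{-n}4^{-n^2}$. From $\tr(AG)=2$ we get $|a_{ij}|\le\tr A\le2(nt)^n4^{n^2}$.

\medskip

Since $A$ and the $x_j$ determine $\alpha$, we conclude that
\[ P(t)\le P(0.97t)\Big(t+\sum_{2\le n\le c_2\log Z}\big(2^{n(n+5)}Z\big)^n\,\big(5(nt)^n4^{n^2}\big)^{n^2}\Big). \]
Taking logarithms,
\[ \log\big(3d\,P(t)\big)\le C\,\big(\log(3d\,P(0.97t))\big)^4, \]
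where $C$ depends only on $t$. After a number of repetitions depending only on $t$, the argument of $P$ falls in the interval $[1,10/9)$, where $P=1$ by Lemma \ref{units}. Thus, for each fixed $t$, $\log P(t)$ is bounded by a polynomial in $\log 3d$. Finally the elements with $H\le t$ lie in $T(1,0,t)$, to which Lemma \ref{count} applies. We summarise the outcome of this section.

\begin{theorem}\label{few}
For each $t\ge1$ there is a constant $C(t)$ such that every order $\cO$ of degree $d$ with the lifting property satisfies
\[ \#\{\theta\in\cO: H(\theta)\le t\}\le\exp\big(C(t)(\log3d)^{C(t)}\big). \]
\end{theorem}

\section{Empty Boxes}

We turn to the geometric side of the argument. We show that a value of a $\IZ$-form gives rise to elements of $\cO$ which behave like its square root. If there were values of every shape at a certain scale, there would be too many of these elements.

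\subsection{Approximate square roots}

It is essential that the constants in the next lemma do not depend on the number of variables.

\begin{lemma}\label{root}
If $\alpha\succ0$ is represented over $\cO$ by a $\IZ$-form, then there is a random element $y$ of $\cO$ such that, for every $i$,
\[ \IE\,\sigma_i(y)^2\le\frac{\sigma_i(\alpha)}{\pi},\qquad \IE\,|\sigma_i(y)|\ge\frac{\sqrt{\sigma_i(\alpha)}}{20}. \]
\end{lemma}
\noindent{\bf Proof.} Write $\alpha$ as in (\ref{rep}). Let $\Lambda\subset\IR^n$ be a lattice with a basis $e_1,\ldots,e_n$ whose Gram matrix is $A$. As $A$ is integral, $\Lambda$ is contained in its dual $\Lambda^*$. In this proof $|v|$ denotes the Euclidean length of $v\in\IR^n$. Put $\rho(v)=e^{-\pi|v|^2}$. For a coset $\Omega$ of a lattice, let $\rho(\Omega)$ be the sum of $\rho$ over $\Omega$, and let $\IE_\Omega$ denote the average over $v\in\Omega$ with weights $\rho(v)/\rho(\Omega)$.

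Choose $v\in\Lambda^*$ with these weights and set $y=\sum_j(v\cdot e_j)x_j\in\cO$. Fix $i$. Then $\sigma_i(y)=v\cdot b$, where $b=\sum_j\sigma_i(x_j)e_j$ and $|b|^2=2\sigma_i(\alpha)$. Put $s^2=|b|^2/2\pi=\sigma_i(\alpha)/\pi$. Completing the square and using Poisson summation, as in \cite{Ba}, we have for real $\lambda$
\begin{equation}\label{mgf}
\IE_{\Lambda^*}\,e^{\lambda\,v\cdot b}=e^{\lambda^2s^2/2}\;\IE_\Lambda\cos(\lambda\,v\cdot b).
\end{equation}
Comparing the coefficients of $\lambda^2$ gives
\begin{equation}\label{sum}
\IE_{\Lambda^*}(v\cdot b)^2+\IE_\Lambda(v\cdot b)^2=s^2,
\end{equation}
and the first inequality follows.

Let $f(x)=\rho(\Lambda+x)$. The main inequality of \cite{RS1} states that, for every lattice and all $x,z\in\IR^n$,
\[ f(x)^2f(z)^2\le f(0)^2f(x+z)f(x-z). \]
Take logarithms, put $z=\lambda b$, and let $\lambda\to0$. We see that the second derivative of $\log f$ along $b$ is least at the origin. At $x$, this derivative equals $4\pi^2$ times the variance of $v\cdot b$ on $\Lambda+x$, minus $2\pi|b|^2$. Hence $\IE_{\Lambda+x}(v\cdot b)^2\ge\IE_\Lambda(v\cdot b)^2$ for every $x$. Since $\Lambda^*$ is a union of cosets of $\Lambda$, the first term in (\ref{sum}) is at least the second, and so $\IE\,\sigma_i(y)^2\ge s^2/2$.

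Next, $x^4/24\le\cosh x$, and (\ref{mgf}) with $\lambda=\pm2/s$ gives $\IE\,\sigma_i(y)^4\le\frac32e^2s^4<12s^4$. By H\"older's inequality,
\[ \IE\,|\sigma_i(y)|\ge\frac{(s^2/2)^{3/2}}{(12s^4)^{1/2}}=\sqrt{\frac{\sigma_i(\alpha)}{96\pi}}, \]
and $96\pi<400$. \hfill$\Box$

\subsection{Stable lattices}

A lattice of co-volume $1$ in $\IR^d$ is {\em stable} if each of its non-zero subgroups has co-volume at least $1$ in its own span. We quote two results.
\begin{itemize}
\item For any lattice of co-volume $1$, the closure of its orbit under the positive diagonal matrices of determinant $1$ contains a stable lattice \cite{SW}.
\item Every point of $\IR^d$ lies within Euclidean distance $c_3\sqrt d$ of any stable lattice. This is proved in \cite[\S 6]{RS2} with a multiple of the supremum of the isotropic constants of symmetric convex bodies in place of $c_3$. That supremum, taken over all dimensions, is finite by \cite{KLe}.
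\end{itemize}
The orbit of $D^{-1/2}\cO$ is compact, by Dirichlet's theorem. So there is $u_0\succ0$ with $\nu(u_0)=D$ for which $u_0^{-1/2}\cO$ is stable. Consider the points of this lattice of length at most $\sqrt d$. Their Voronoi cells have volume $1$ and lie in the ball of radius $(1+c_3)\sqrt d$. Since $V_d\le(2\pi e/d)^{d/2}$, it follows that
\begin{equation}\label{stable}
\#\{y\in\cO:\av(y^2/u_0)\le1\}\le c_4^{\,d}.
\end{equation}

\begin{theorem}\label{box}
There is an absolute constant $\kappa>0$ such that, for every order $\cO$ with the lifting property, there is $w\succ0$ with $\nu(w)\ge\kappa D$ for which no $\alpha\in\cO$ satisfies $w\prec\alpha\prec3w$.
\end{theorem}
\noindent{\bf Proof.} Let $J=20000$ and $q=2J+1$. Fix a positive integer $k$ with $e^{k/(2J^2)}>c_4$, and put
\[ \kappa=q^{-2k},\qquad u=\kappa u_0,\qquad \|y\|_u^2=\av(y^2/u). \]
For a vector of signs $\epsilon\in\{\pm1\}^d$, let $w^\epsilon$ have $i$-th coordinate $Ju_i$ if $\epsilon_i=1$, and $u_i$ if $\epsilon_i=-1$. Then $\nu(w^\epsilon)\ge\kappa D$. Suppose, for a contradiction, that for every $\epsilon$ there is $\alpha^\epsilon\in\cO$ with $w^\epsilon\prec\alpha^\epsilon\prec3w^\epsilon$.

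Choose $\epsilon$ uniformly at random, and then choose $y$ by applying Lemma \ref{root} to $\alpha^\epsilon$. Define
\[ W(\epsilon,y)=\av\big(\epsilon\,|y|/\sqrt u\,\big), \]
so that $|W(\epsilon,y)-W(\epsilon,y')|\le\|y-y'\|_u$. Given $\epsilon$, the expected value of $|\sigma_i(y)|/\sqrt{u_i}$ is at least $\sqrt J/20>7$ if $\epsilon_i=1$, and at most $1$ if $\epsilon_i=-1$. Hence $\IE\,W\ge3$. Also $\IE\,\|y\|_u^2\le J$, so the event $\|y\|_u>J$ contributes at most $1$ to $\IE\,W$.

Let $Y$ be a maximal subset of $\{y\in\cO:\|y\|_u\le J\}$ which contains $0$ and whose points are at mutual distance at least $1$. Put $W^*(\epsilon)=\max_{y'\in Y}W(\epsilon,y')\ge0$. If $\|y\|_u\le J$, then $W(\epsilon,y)\le1+W^*(\epsilon)$. Therefore $\IE\,W^*\ge1$. For $\lambda>0$, Jensen's inequality and $\cosh x\le e^{x^2/2}$ give the standard estimate
\[ e^\lambda\le\IE\,e^{\lambda W^*}\le\sum_{y'\in Y}\IE\,e^{\lambda W(\epsilon,y')}\le|Y|\,e^{\lambda^2J^2/(2d)}. \]
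Taking $\lambda=d/J^2$, we find that $|Y|\ge e^{d/(2J^2)}$.

Now form the sums $y_0+qy_1+\cdots+q^{k-1}y_{k-1}$ with all $y_j\in Y$. They are distinct. For if two sequences last differ in position $j$, the distance between their sums is at least $q^j-2J(q^j-1)/(q-1)=1$. Each sum $y$ has $\|y\|_u\le q^k$, that is, $\av(y^2/u_0)\le1$. There are $|Y|^k>c_4^{\,d}$ of them, contrary to (\ref{stable}). \hfill$\Box$

\section{Using the dual lattice}

Let $\cO$ have the lifting property, and let $w$ be as in Theorem \ref{box}. We now convert the empty box into a supply of elements of bounded height. Let $u$ be the positive scalar multiple of $w$ with $\nu(u)=\kappa D$, so that $u_i\le w_i$ for all $i$. The lattice dual to $\cO$ in $\IR^d$ is the codifferent $\cO^\vee\subset K$, which is an $\cO$-module. Put $\Gamma=u\,\cO^\vee$. Comparing co-volumes, for non-zero $v\in\Gamma$ we have
\begin{equation}\label{index}
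[\Gamma:v\cO]=(\nu(v)/\kappa)^d,\qquad\mbox{and so}\qquad \nu(v)\ge\kappa .
\end{equation}
In particular, a half-open cube of side $\kappa$ parallel to the axes contains at most one point of $\Gamma$. It follows that
\begin{equation}\label{tail}
\sum_{v\in\Gamma}H(v)^{-3d/4}\le B^d,\qquad B=\sum_{j\in\IZ}\ \max_{j\kappa\le x\le(j+1)\kappa}(1+x^2)^{-3/4}<\infty .
\end{equation}

The function $\prod_i\max\{0,1-|x_i-2w_i|/w_i\}$ vanishes on $\cO$. Its Fourier transform at $\xi$, divided by its value at $0$, has absolute value
\[ \prod_i\left(\frac{\sin\pi w_i\xi_i}{\pi w_i\xi_i}\right)^2\le\prod_i\frac1{1+w_i^2\xi_i^2}\le H(u\xi)^{-d}. \]
By (\ref{tail}) this is summable over $\cO^\vee$, and Poisson summation applies. The terms with $\xi\ne0$ must cancel the term with $\xi=0$, so
\begin{equation}\label{poisson}
\sum_{v\in\Gamma,\ v\ne0}H(v)^{-d}\ge1 .
\end{equation}

Put $X=(2B)^4$ and $U=\{v\in\Gamma:H(v)\le X\}$. By (\ref{tail}), the points outside $U$ contribute at most $X^{-d/4}B^d\le1/2$ to (\ref{poisson}). By (\ref{amgm}) and (\ref{index}), each non-zero point of $U$ contributes at most $(1+\kappa^2)^{-d}$. Thus $U$ contains a non-zero point $\eta$ and, counting $0$ as well,
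\[ |U|\ge1+\tfrac12(1+\kappa^2)^d\ge(1+\kappa^2)^{d/2}. \]

The quotients $v/\eta$ with $v\in U$ need not lie in $\cO$, so we enlarge $U$ before dividing. The following inequalities are immediate from the corresponding ones in each coordinate:
\[ \nu(v-v')^2\le H(v)H(v'),\quad H(v\pm v')\le2H(v)H(v'),\quad H(pv)\le p^2H(v)\quad(p\ge1). \]
Fix an integer $p>X/\kappa$, and then an integer $l$ with $(1+\kappa^2)^{l/2}\ge2p$. For $v,v'\in U$ we have $\nu(v-v')\le X<p\kappa$. By (\ref{index}), distinct points of $U$ are therefore incongruent modulo $p\Gamma$, and $[\Gamma:\eta\cO]\le p^d$.

Consequently the sums $v_0+pv_1+\cdots+p^{l-1}v_{l-1}$ with all $v_j\in U$ are distinct. There are at least $(2p)^d$ of them, and by induction on $l$ each has $H\le(2p^2X)^l$. Some coset of $\eta\cO$ contains at least $2^d$ of these sums. Subtracting one of them from each, we obtain $2^d$ elements $\theta\in\cO$ with $H(\eta\theta)\le2(2p^2X)^{2l}$. For these elements,
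\[ \kappa^2H(\theta)\le\nu(\eta^2+\eta^2\theta^2)\le H(\eta)H(\eta\theta)\le2X(2p^2X)^{2l}. \]
As $\kappa,X,p$ and $l$ are absolute constants, we have proved:

\begin{theorem}\label{many}
There is an absolute constant $c_5$ such that every order $\cO$ of degree $d$ with the lifting property contains at least $2^d$ elements $\theta$ with $H(\theta)\le c_5$.
\end{theorem}

\section{The final count}

We can now prove Theorem \ref{main}. If $\cO$ has the lifting property, then Theorems \ref{few} and \ref{many} give
\[ d\log2\le C(c_5)\,(\log3d)^{C(c_5)}. \]
Hence $d\le d_0$ for an absolute constant $d_0$. This is already Corollary \ref{degree}.

It remains to treat each degree $d\le d_0$. For maximal orders this is done in \cite{KKL}. We give a short argument for all orders, modelled on that of \cite{KY2}. Recall that the {\em house} of $x$ is $\max_i|\sigma_i(x)|$.

Let $x\in\cO$ have house $h>3d\,4^d$. Then $\alpha=x+\lfloor h\rfloor+1$ is totally positive, with house at most $3h$. Represent $\alpha$ as in Lemma \ref{reduced}. Since $\|x_j\|\le2^d$, for all $i$ and $j$ we have
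\[ \sigma_i(x_j)^2\le d\,4^d\,\sigma_i(\alpha)\le3d\,4^dh<h^2 . \]
So $x$ is a polynomial with integer coefficients in elements of $\cO$ of smaller house. Only finitely many elements of $\cO$ have house less than $h$. By induction, $\cO$ is generated as a ring by its elements of house at most $3d\,4^d$.

These generators belong to the set of algebraic integers of degree at most $d_0$ and house at most $3d_04^{d_0}$. That set is finite, so its subsets generate only finitely many rings. This completes the proof. \hfill$\Box$

\medskip

\noindent{\bf Remark.} The descent in \S 3.3 depends on the constant $9/10$ in Lemma \ref{reduced} being less than $1$, and on the factor $2$ gained from Schur's bound. For this reason the proof does not apply when only the multiples of a fixed integer $m>1$ are assumed to be represented. That variant is treated, in fixed degree, in \cite{KY2}.

\end{document}
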